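# How well can a convex body be approximated by a small polytope or spectrahedron?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the largest Banach–Mazur distance from an $n$-dimensional convex body to the polytopes with $N$ vertices, or with $N$ facets, has order $1+n/\log N$ whenever $N\ge(1+\delta)n$. The same order holds for spectrahedra of size $N$ and for their projections whenever $N\ge n^{1/2+\delta}$. The lower bound allows an arbitrary centre of homothety, a setting in which earlier lower bounds for $N\ge 2n$ had order at most $\sqrt n$. The upper bound improves the known $O(n/\log(N/n))$. For spectrahedra, it uses the quadratic-form construction that Veomett applied to the traveling salesman polytope. We also determine the order of the doubly logarithmic covering number of the non-symmetric Banach–Mazur compactum at all scales up to $cn/\log n$.

## 1. Introduction

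A convex body in $\mathbb R^n$, $n\ge2$, is a compact convex set with nonempty interior. The Banach–Mazur distance $d(K,L)$ is the infimum of those $\lambda\ge1$ for which
$$TL\subset K\subset z+\lambda(TL-z)$$
for some invertible affine map $T$ and some point $z$. It is symmetric and submultiplicative. If $\lambda>1$, then $z\in TL$, because the contraction $y\mapsto z+(y-z)/\lambda$ maps $TL$ into itself.

We consider four affinely invariant classes of convex bodies:

- $\mathsf V_N$: polytopes with at most $N$ vertices.
- $\mathsf F_N$: polytopes with at most $N$ facets.
- $\mathsf S_N$: spectrahedra $\{y:A(y)\succeq0\}$, where $A$ is an affine map into the symmetric $N\times N$ matrices.
- $\mathsf L_N$: affine images of affine sections of the cone of positive semidefinite $N\times N$ matrices.

Then $\mathsf F_N\subset\mathsf S_N\subset\mathsf L_N$ and $\mathsf V_N\subset\mathsf L_N$. The class $\mathsf L_N$ also contains all projections of polytopes with $N$ facets. The problem, which goes back at least to Barvinok and Veomett [BV], is to determine
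$$D_{\mathsf X}(n,N)=\sup_K\ \inf_{P\in\mathsf X_N}d(K,P).$$

### Previous results

For centrally symmetric bodies and polytopes, the answer is $\sqrt{n/\log N}$ up to logarithmic factors; see Barvinok [Bar]. Litvak, Rudelson and Tomczak-Jaegermann [LRT] proved a corresponding lower bound for projections of polytopes.

For general bodies, the best upper bound was $O(1+n/\log(N/n))$. See Szarek [Sz] and Naszódi [Na], and Brazitikos, Chasapis and Hioni [BCH] for $N$ proportional to $n$.

Huang and Rudelson [HR] recently proved a lower bound $cn/\log N$ for polytopes with $Cn^2\le N\le e^{cn}$, when the centre of homothety is *prescribed* to be the barycentre. This does not bound $D_{\mathsf X}$, where the centre is free. To my knowledge, the best lower bounds on $D_{\mathsf X}$ for $N\ge2n$ came from symmetric bodies and had order at most $\sqrt n$. For polynomial $N$, it was therefore open whether the answer is near $\sqrt n$ or near $n$.

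### New results

Throughout, $c,C$ denote positive absolute constants and logarithms are natural. We write $|\cdot|$ for the Euclidean norm and $B$ for its unit ball.

**Theorem 1.** Let $0<\delta\le1/2$ and $n\ge n_0(\delta)$.

(a) If $N\ge(1+\delta)n$ and $\mathsf X\in\{\mathsf V,\mathsf F,\mathsf S,\mathsf L\}$, then
$$c\Big(1+\frac n{\log N}\Big)\le D_{\mathsf X}(n,N)\le1+\frac{220\,n}{\log N}.$$

(b) If $N\ge n^{1/2+\delta}$ and $\mathsf X\in\{\mathsf S,\mathsf L\}$, then
$$c\Big(1+\frac n{\log N}\Big)\le D_{\mathsf X}(n,N)\le1+\frac{220\,n}{\delta\log N}.$$

Thus $1.01n$ vertices already achieve distance $O(n/\log n)$, where the previous bound was $O(n)$. Semidefinite descriptions of any fixed polynomial size improve on this by at most a constant factor in the worst case.

The ranges of $N$ are nearly maximal. For $N=n+1$, the distance from the ball to the simplex is $n$. The class $\mathsf L_N$ is empty if $N(N+1)/2<n$. We do not determine the answer in the remaining windows, which are $N=(1+o(1))n$ for polytopes and $N=n^{1/2+o(1)}$ for spectrahedra.

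Let $\mathcal N(n,\lambda)$ be the smallest size of a family of convex bodies such that every convex body in $\mathbb R^n$ is within distance $\lambda$ of a member.

**Theorem 2.** For $4\le\lambda\le cn/\log n$,
$$c\,n/\lambda\le\log\log\mathcal N(n,\lambda)\le C\,n/\lambda .$$

For symmetric bodies and fixed $\lambda$, the order $n$ is due to Pisier [Pi]. Theorem 2 shows that the obstruction $cn/\log N$ applies to *every* scheme that describes bodies, up to affine maps, by $N\ge n$ bits.

### The method

The upper bound for spectrahedra follows the scheme of Veomett [Ve], who credits the construction to Barvinok. Take affine functions $f_\alpha$ that are nonnegative on $K$, and a space $H$ of test functions of the index $\alpha$. Put
$$P=\Big\{y:\ \sum_\alpha f_\alpha(y)\,h(\alpha)^2\ge0\ \text{ for all }h\in H\Big\}.\tag{1}$$
This set contains $K$ and is defined by a matrix inequality of size $\dim H$.

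Suppose that for every affine $f\ge0$ on $K$ we can write
$$f+(\lambda-1)f(z)=\sum_\alpha w_\alpha f_\alpha,$$
where $w$ is a sum of squares from $H$. Then $P\subset z+\lambda(K-z)$. This is the mechanism of [Ve, Lemma 4.1], where $\alpha$ runs over Hamiltonian cycles and $H$ consists of low-degree polynomials.

We choose the functions and the test space differently. One block of about $n$ functions represents every small perturbation of a constant. Here "small" refers to a norm defined by few functionals. A second, random block only has to represent the target up to such a perturbation, so it can have far fewer than $n$ elements.

The lower bounds use the fact that the error allowed for $f$ is proportional to $f(z)$. Among $m$ nonnegative functions with sum at most $1$, one is at most $1/m$ at $z$, wherever $z$ lies. We attach a hard low-dimensional body to each of them.

## 2. Lower bounds

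Fix $2\le k<n$ and put $m=\lfloor n/(k+1)\rfloor$. Write points of $\mathbb R^n$ as $(t_1,x_1,\dots,t_m,x_m,w)$, with $t_j\in\mathbb R$, $x_j\in\mathbb R^k$ and $w\in\mathbb R^{n-m(k+1)}$. For a convex body $F\subset B\subset\mathbb R^k$, define
$$J(F)=\Big\{t_j\ge0,\ x_j\in t_jF\ (1\le j\le m),\quad\sum_jt_j\le1,\quad w\in[0,1]^{n-m(k+1)}\Big\}.$$
This is a convex body in $[-1,1]^n$. For a unit vector $u\in\mathbb R^k$, consider the linear functional
$$\varphi_{j,u}=\langle x_j,u\rangle-t_j/2 .$$

**Lemma 3.** Let $Q$ be a convex body with $Q\subset J(F)\subset z+\lambda(Q-z)$ and $1<\lambda\le m/6$. There is an index $j$ such that, for every unit vector $u$:

(i) if $u\in F$, then $\max_Q\varphi_{j,u}\ge 3/(2m)$;

(ii) if $\langle x,u\rangle\le1/2$ on $F$, then $\max_Q\varphi_{j,u}\le0$.

*Proof.* Since $z\in J(F)$, some $j$ has $t_j(z)\le1/m$. As $|x_j(z)|\le t_j(z)$, we get $\varphi_{j,u}(z)\ge-3/(2m)$.

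If $u\in F$, let $y\in J(F)$ have $t_j=1$, $x_j=u$ and all other coordinates zero. The point $(1-1/\lambda)z+y/\lambda$ lies in $Q$. The value of $\varphi_{j,u}$ there is at least $\frac1{2\lambda}-\frac3{2m}\ge\frac3{2m}$. This proves (i).

In case (ii), $\varphi_{j,u}\le0$ on all of $J(F)$. ∎

We use the standard fact that a cap $\{u\in S^{k-1}:\langle u,v\rangle\ge1/2\}$, with $|v|=1$, has normalized measure at most $e^{-k/8}$ [Bal, Lemma 2.2].

### 2.1 An explicit body for polytopes

**Proposition 4.** Let $k=\lfloor8\log N\rfloor+1<n$. Every $P\in\mathsf V_N\cup\mathsf F_N$ satisfies
$$d(J(B),P)\ge\frac16\Big\lfloor\frac n{k+1}\Big\rfloor .$$

*Proof.* Suppose that the distance is less than $m/6$.

If $P\in\mathsf V_N$, apply Lemma 3 to an affine image of $P$. For each unit $u$, some vertex $v$ satisfies
$$\langle x_j(v),u\rangle>t_j(v)/2\ge|x_j(v)|/2.$$
So $N$ caps cover the sphere, contradicting $Ne^{-k/8}<1$.

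If $P\in\mathsf F_N$, arrange that $J(B)\subset P\subset z+\lambda(J(B)-z)$ with $1<\lambda\le m/6$. Choose $j$ with $t_j(z)\le1/m$. Let $P'\subset\mathbb R^k$ be the section of $P$ in which $x_j$ is free, $t_j=1$, and all other coordinates vanish. Then $B\subset P'$. Every $x\in P'$ satisfies
$$|x+(\lambda-1)x_j(z)|\le1+(\lambda-1)t_j(z),$$
so $|x|\le1+2\lambda/m<2$.

The polytope $P'$ is defined by at most $N$ inequalities $\langle a_i,x\rangle\le1$ with $|a_i|\le1$. For each unit $u$ we have $2u\notin P'$, so some $i$ has $\langle a_i,u\rangle>1/2\ge|a_i|/2$. Again $N$ caps cover the sphere. ∎

### 2.2 General classes

For a class $\mathcal X$ of convex bodies, consider its members contained in $[-1,1]^n$. Let $E(\mathcal X)$ be the smallest number of parts, each of Hausdorff diameter at most $1/(2n)$, into which these members can be partitioned.

**Lemma 5.** Let $\mathcal X$ be affinely invariant. If every convex body is at distance less than $m/6$ from some member of $\mathcal X$, then
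$$e^{k/8}\log2\le\log n+\log E(\mathcal X).$$

*Proof.* Let $U\subset S^{k-1}$ be a maximal set with pairwise inner products at most $1/2$. Its caps cover the sphere, so $|U|\ge e^{k/8}$.

For $S\subset U$, put $F_S=\operatorname{conv}(S\cup\frac12B)$. Choose $Q_S\in\mathcal X$ satisfying the hypothesis of Lemma 3 for $F_S$, and let $j=j(S)$ be the resulting index. Then $\max_{Q_S}\varphi_{j,u}$ is at least $3/(2m)$ for $u\in S$, and at most $0$ for $u\in U\setminus S$.

Each $\varphi_{j,u}$ is $2$-Lipschitz, so its maximum varies by at most $1/n<3/(2m)$ within one part. Hence $j(S)$ and the part containing $Q_S$ determine $S$. It follows that $2^{|U|}\le mE(\mathcal X)$. ∎

The next lemma adapts the rescaling and rounding idea of Briët, Dadush and Pokutta [BDP]. We use the following consequence of Cramer's rule. If a simplex has maximal volume among those with vertices in a compact set, then every point of that set has barycentric coordinates in $[-1,1]$.

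**Lemma 6.** (a) $\log E(\mathsf L_N)\le C(nN)^5$.

(b) If $\mathcal X$ consists of the invertible affine images of one body, then $\log E(\mathcal X)\le Cn^3$.

*Proof.* (a) Let $Q=\pi(\Omega)\subset[-1,1]^n$, where $\Omega$ is an affine section of the positive semidefinite cone and $\pi$ is affine. Choose a finite set $Y\subset\Omega$, with at least two elements, whose image is a $1/(4n)$-net of $Q$.

Restrict all matrices in $\operatorname{aff}Y$ to the sum of the ranges of the elements of $Y$. Let $r\le N$ be the dimension of this sum. Maximize the determinant on $\operatorname{conv}Y$, and change basis so that the maximizer is $I_r$. Differentiating $\log\det(I+\varepsilon(X-I))$ at $\varepsilon=0$ gives $\operatorname{tr}X\le r$ for $X\in Y$. So all entries of these matrices lie in $[-N,N]$.

Choose $X_0,\dots,X_p\in Y$ spanning a simplex of maximal volume in $\operatorname{aff}Y$. Here $p+1\le2N^2$. Put $\eta=1/(24N^3n^2)$. Label $Q$ by $r$, $p$, and the entries of all $X_i$ and $\pi(X_i)$, rounded down to multiples of $\eta$. The number of labels is at most
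$$2N^3(2N/\eta+1)^{2N^2(N^2+n)}\le e^{C(nN)^5}.$$

Suppose that $Q'$, with primed data, has the same label. Write $X\in Y$ as $\sum c_iX_i$ with $\sum c_i=1$ and $|c_i|\le1$. Put $X'=\sum c_iX_i'$ and $\varepsilon=2N^3\eta$. Then
$$\|X'-X\|_{\rm op}\le\varepsilon,\qquad|\pi'(X')-\pi(X)|\le\varepsilon\sqrt n.$$
The matrix $X''=(X'+\varepsilon I)/(1+\varepsilon)$ is positive semidefinite and lies in $\operatorname{aff}Y'$. Hence $\pi'(X'')\in Q'$. Since $\pi'(I)$ and $\pi(X)$ lie in the cube,
$$|\pi'(X'')-\pi(X)|\le3\varepsilon\sqrt n\le1/(4n).$$
So every point of $Q$ is within $1/(2n)$ of $Q'$. The same holds with $Q$ and $Q'$ exchanged.

(b) Fix a simplex of maximal volume in the body. Label an affine image by the images of its $n+1$ vertices, rounded down to multiples of $1/(4n^3)$. Images with equal labels have Hausdorff distance at most $(n+1)\sqrt n/(4n^3)\le1/(2n)$. There are at most $(8n^3+1)^{n(n+1)}$ labels. ∎

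**Proof of the lower bounds in Theorem 1.** Take $k=\lceil C_1\log(nN)\rceil$ with a large absolute constant $C_1$. If $k<n$, then Lemma 6(a) shows that the conclusion of Lemma 5 fails for $\mathsf L_N$. Hence
$$D_{\mathsf L}(n,N)\ge\frac16\Big\lfloor\frac n{k+1}\Big\rfloor.$$
This inequality is trivial if $k\ge n$. Also $D_{\mathsf L}\ge1$, and $\log(nN)\le3\log N$ for $N\ge\sqrt n$. Thus $D_{\mathsf L}\ge c(1+n/\log N)$. The other three classes are contained in $\mathsf L_N$. ∎

## 3. Upper bounds

We prove the following quantitative statement.

**Theorem 7.** Let $K\subset\mathbb R^n$ be a convex body, $0<\delta\le1$ and $s\ge1$. Each of the following exists within distance $1+5n/s$ of $K$:

- a polytope with at most $(1+\delta)n+C_\delta e^{22s}\log^3n$ vertices;
- a polytope with at most that many facets;
- a spectrahedron of size at most $Ce^{22s}\sqrt n\log^2n$.

In §§3.1–3.3, $G\subset B$ is a convex body carrying a finitely supported probability measure $\sigma$ on unit vectors, with
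$$\int x\,d\sigma=0,\qquad\int xx^T\,d\sigma=I/n.\tag{2}$$
By Carathéodory's theorem, we may assume that $\sigma$ has at most $(n+1)^2$ atoms. By (2), the origin is interior to $G$. Put
$$\mathcal C=\{(t,x):t\ge0,\ x\in tG\}\subset\mathbb R^{n+1},\qquad\mathbf 1=(1,0)\in\operatorname{int}\mathcal C .$$
Every $f=(t,x)\in\mathcal C$ satisfies $|f|\le2t$.

### 3.1 The first block

We use the theorem of Batson, Spielman and Srivastava [BSS]. If $A=\sum x_ix_i^T$ with $x_i\in\mathbb R^n$, there are weights $w_i\ge0$, at most $\lceil(1+\delta)n\rceil$ of them nonzero, such that
$$A\preceq\sum w_ix_ix_i^T\preceq\kappa A .$$
Here $\kappa$ depends only on $\delta$. Its application to John decompositions is due to Srivastava [Sr].

**Lemma 8.** There are $f_0,f_1,\dots,f_M\in\mathcal C$ with $M\le(1+\delta)n+2$, and a linear map $\beta:\mathbb R^{n+1}\to\mathbb R^M$, such that for all $v$,
$$f_0+\sum_{i=1}^Mf_i=n\mathbf 1,\qquad v=\sum_{i=1}^M\beta_i(v)f_i,\qquad|\beta(v)|\le R|v|.$$
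Here $R=C_\delta\log n\ge1$.

*Proof.* Put $\mu=\lceil40\log n\rceil$ and draw $x_1,\dots,x_{n\mu}$ independently from $\sigma$. Let $A=\sum x_ix_i^T$ and $u=\sum x_i$.

By the matrix Chernoff inequality [Tr, Theorem 1.1], the bounds
$$\tfrac\mu2I\preceq A\preceq2\mu I$$
fail with probability at most $2ne^{-\mu/8}$. For a fixed unit vector $x$, the sum $\langle x,u\rangle$ has variance $\mu$, and its terms are centred and bounded by $1$. Bernstein's inequality gives $\Pr(\langle x,u\rangle>\mu)\le e^{-3\mu/8}$. We can therefore fix a sample for which the matrix bounds hold and $\langle x,u\rangle\le\mu$ for every atom $x$ of $\sigma$.

By (2), $(1-\langle x,u\rangle/\mu)\,d\sigma$ is a probability measure with barycentre $-u/(n\mu)$. So $-u\in n\mu G$.

Apply [BSS] to the sample and let $Z=\{i:w_i>0\}$. The $x_i$ are unit vectors, so $w_i\le2\kappa\mu$. Hence
$$A_Z:=\sum_{i\in Z}x_ix_i^T\succeq\frac A{2\kappa\mu}\succeq\frac I{4\kappa}.$$
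Moreover, $-\sum_{i\in Z}x_i=-u+\sum_{i\notin Z}x_i\in2n\mu G$. Therefore the vectors
$$g_0=\Big(2n\mu,-\sum_{i\in Z}x_i\Big),\qquad g_i=(1,x_i)\ \ (i\in Z),\qquad g_*=n\mathbf 1$$
lie in $\mathcal C$. Their sum is $\Lambda\mathbf 1$ with $\Lambda\le Cn\log n$.

For $v=(t,x)$, put $c_i=\langle A_Z^{-1}x,x_i\rangle$ for $i\in Z$, and $c_*=(t-\sum_Zc_i)/n$. Then
$$v=\sum_Zc_ig_i+c_*g_*,\qquad\sum_Zc_i^2=\langle A_Z^{-1}x,x\rangle\le4\kappa|x|^2.$$
By Cauchy–Schwarz, $|c_*|\le C_\delta|v|$. Multiply all the vectors $g$ by $n/\Lambda$ and all the coefficients by $\Lambda/n$. ∎

We form one of two subcones $\mathcal Q_0\subset\mathcal C$.

**Polyhedral case.** Let $\mathcal Q_0=\operatorname{cone}(f_0,\dots,f_M)$. It contains
$$n\mathbf 1+v=f_0+\sum_i(1+\beta_i(v))f_i$$
whenever $\max_i|\beta_i(v)|\le1$. Put $\Xi=\{\pm\beta_i:1\le i\le M\}$.

**Semidefinite case.** Take $\delta=1$, and let $b=O(\sqrt n)$ be the least integer with $\binom b2\ge M$. After padding with zero vectors and zero functionals, index $f_1,\dots,f_M$ and $\beta_1,\dots,\beta_M$ by the edges $ij$ of the complete graph on $b$ vertices. The test functions in (1) will be $ij\mapsto h_i+h_j$, for $h\in\mathbb R^b$. Accordingly, let
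$$\mathcal Q_0=\operatorname{cone}\Big(\{f_0\}\cup\Big\{\sum_{i<j}(h_i+h_j)^2f_{ij}:h\in\mathbb R^b\Big\}\Big).$$
This cone contains $f_0+\sum_{i<j}(\rho_{ii}+\rho_{jj}+2\rho_{ij})f_{ij}$ for every $\rho\succeq0$.

Let $\Gamma(v)$ be the symmetric matrix with zero diagonal and off-diagonal entries $\beta_{ij}(v)$. Taking $\rho=(I+\Gamma(v))/2$ shows that $n\mathbf 1+v\in\mathcal Q_0$ whenever $\|\Gamma(v)\|_{\rm op}\le1$.

Choose a $1/4$-net $W$ of $S^{b-1}$ with $|W|\le9^b$. Then $\|\Gamma\|_{\rm op}\le2\max_{h\in W}|h^T\Gamma h|$ for every symmetric $\Gamma$. Let $\Xi$ consist of the functionals $v\mapsto\pm2h^T\Gamma(v)h$, for $h\in W$. Note that $|h^T\Gamma(v)h|\le\sqrt2\,|\beta(v)|$.

In both cases, $\Xi$ is a finite symmetric set of functionals of Euclidean norm at most $3R$. It defines a norm $\|v\|=\max_{\xi\in\Xi}\xi(v)$, and
$$\|v\|\le1\quad\Longrightarrow\quad n\mathbf 1+v\in\mathcal Q_0.\tag{3}$$
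We have $1\le\log|\Xi|\le C\log n$ in the polyhedral case, and $1\le\log|\Xi|\le C\sqrt n$ in the semidefinite case.

### 3.2 A reference measure

For $a\in\mathbb R^{n+1}$ and a linear functional $\ell$, let $\nu$ be the probability measure on $\mathcal C$ with density proportional to $e^{-V}$, where
$$V(x)=\frac{|x-a|^2}{2s^2}+\ell(x).$$
Call $(a,\ell)$ *balanced* if the barycentre of $\nu$ is $a$.

**Lemma 9.** If $\ell$ is the first coordinate, then some $a$ makes $(a,\ell)$ balanced. If $a\in\operatorname{int}\mathcal C$, then some $\ell$ makes $(a,\ell)$ balanced.

*Proof.* In the first case, $e^{-\ell}$ is integrable on $\mathcal C$. Hence
$$\Phi(a)=\int_{\mathcal C}e^{-|x-a|^2/(2s^2)-\ell(x)}\,dx$$
tends to zero at infinity and attains its maximum. The equation $\nabla\Phi(a)=0$ is the balance condition.

In the second case, consider
$$\ell\mapsto\int_{\mathcal C}e^{-|x-a|^2/(2s^2)-\ell(x-a)}\,dx.$$
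This tends to infinity as $|\ell|\to\infty$, because $\mathcal C$ contains a ball around $a$. Its gradient vanishes at a minimizer, which is again the balance condition. ∎

**Lemma 10.** Let $(a,\ell)$ be balanced, let $X\sim\nu$, and put
$$\mathcal F=\{f\in\mathcal C:\ |f|\le2s,\ \ell(f)\le s\}.$$

(a) $\ell\ge0$ on $\mathcal C$, and $\ell(a)\le n+1$.

(b) $\mathbb E\,e^{\theta(X-a)}\le e^{s^2|\theta|^2/2}$ for every linear functional $\theta$.

(c) $\Pr\big(\theta(X)\ge\theta(a+f)\big)\ge e^{-10s}$ for every linear functional $\theta$ and every $f\in\mathcal F$.

*Proof.* (a) For $f\in\mathcal C$ and $\varepsilon\ge0$, we have $\mathcal C+\varepsilon f\subset\mathcal C$. So $\int_{\mathcal C}e^{-V(x+\varepsilon f)}dx\le\int_{\mathcal C}e^{-V(x)}dx$. Differentiating at $\varepsilon=0$ gives
$$0\le\mathbb E\,\partial_fV(X)=\ell(f).$$
Next, $r^{n+1}\int_{\mathcal C}e^{-V(rx)}dx$ does not depend on $r>0$. Differentiating at $r=1$ gives
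$$n+1=\mathbb E\langle\nabla V(X),X\rangle=s^{-2}\,\mathbb E|X-a|^2+\ell(a).$$

(b) For fixed $\ell$, the function $\Phi$ above is log-concave by Prékopa's theorem. Its critical point $a$ is therefore a maximum. The inequality $\Phi(a+s^2\theta)\le\Phi(a)$ is exactly (b). Expanding (b) to second order also gives $\mathbb E\,\theta(X-a)^2\le s^2|\theta|^2$.

(c) Let $H=\{x\in\mathcal C:\theta(x)\ge\theta(a)\}$. Grünbaum's inequality for log-concave measures [LV, Lemma 5.4] gives $\nu(H)\ge1/e$. We have
$$V(x+f)-V(x)=\frac{\langle x-a,f\rangle}{s^2}+\frac{|f|^2}{2s^2}+\ell(f).$$
Since $\mathbb E|\langle X-a,f\rangle|\le s|f|\le2s^2$, the conditional mean of this expression on $H$ is at most $2e+2+s$. As $H+f\subset\mathcal C$, Jensen's inequality gives
$$\nu(H+f)=\int_He^{-(V(x+f)-V(x))}\,d\nu(x)\ge e^{-3-2e-s}\ge e^{-10s}.$$
Finally, $\theta\ge\theta(a+f)$ on $H+f$. ∎

Part (c) is analogous to the cap estimate for the uniform measure used in [Na]. The Gaussian factor supplies (b), which lets the sample below be much smaller than the dimension.

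### 3.3 The second block

The next proof is an instance of Mendelson's small-ball method [Me].

**Lemma 11.** Let $(a,\ell)$ be balanced. There are $X_1,\dots,X_T\in\mathcal C$, with $T\le CR^2e^{22s}\log|\Xi|$, such that the cone $\mathcal Q=\mathcal Q_0+\operatorname{cone}(X_1,\dots,X_T)$ satisfies
$$n\mathbf 1+a+\mathcal F\subset\mathcal Q\subset\mathcal C.\tag{4}$$

*Proof.* Let $\Theta=\operatorname{conv}\Xi$, the dual unit ball of $\|\cdot\|$. For $\theta\in\Theta$, put
$$\omega(\theta)=\max_{f\in\mathcal F}\theta(f),\qquad Y_\theta(x)=\theta(x-a)-\omega(\theta).$$
Then $|\omega(\theta)|\le6Rs$. The function $\psi(u)=\min(1,\max(0,1+u))$ is $1$-Lipschitz. By Lemma 10(c), $\mathbb E\,\psi(Y_\theta(X))\ge e^{-10s}$ for every $\theta\in\Theta$.

Draw $X_1,\dots,X_T$ independently from $\nu$, and let $\epsilon_i$ be independent random signs. Symmetrization and the contraction principle for Rademacher sums [LT, Chapters 4 and 6] give
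$$\begin{aligned}
\Delta&:=\mathbb E\sup_{\theta\in\Theta}\Big(\mathbb E\,\psi(Y_\theta(X))-\frac1T\sum_i\psi(Y_\theta(X_i))\Big)\\
&\le\frac2T\,\mathbb E\sup_{\theta\in\Theta}\sum_i\epsilon_iY_\theta(X_i)\\
&\le\frac2T\Big(\mathbb E\max_{\xi\in\Xi}\sum_i\epsilon_i\,\xi(X_i-a)+6Rs\sqrt T\Big).
\end{aligned}$$
By Lemma 10(b), each sum in the last maximum is subgaussian with variance proxy $9R^2s^2T$. The expected maximum is therefore at most $3Rs\sqrt{2T\log|\Xi|}$. Thus
$$\Delta\le21Rs\sqrt{\frac{\log|\Xi|}T}.$$
For $T=\lceil441R^2e^{22s}\log|\Xi|\rceil$, this is less than $e^{-10s}$.

Hence there is a sample with $\sum_i\psi(Y_\theta(X_i))>0$ for all $\theta\in\Theta$. For this sample,
$$\max_i\theta(X_i)>\theta(a+f)-1\qquad\text{for all }\theta\in\Theta,\ f\in\mathcal F.$$
By separation, each $a+f$ equals $p+v$ with $p\in\operatorname{conv}(X_1,\dots,X_T)$ and $\|v\|\le1$. Now (3) gives (4). ∎

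### 3.4 Proof of Theorem 7

We use John's theorem (see [Bal]). If $B$ is the circumscribed ellipsoid of minimal volume of $K$, or its inscribed ellipsoid of maximal volume, then the contact points carry a measure satisfying (2).

**Vertices.** Position $K$ so that $B$ is its minimal circumscribed ellipsoid, and take $G=K$. Let $\ell$ be the first coordinate and choose $a$ by Lemma 9. Use the polyhedral case of Lemma 11. The set
$$P=\{x:(1,x)\in\mathcal Q\}\subset K$$
is a polytope with at most $M+1+T$ vertices.

Write $n\mathbf 1+a=\tau(1,z)$. By Lemma 10(a), $0<\tau\le2n+1$. For $y\in K$ we have $s(1,y)\in\mathcal F$, so (4) gives $(\tau z+sy)/(\tau+s)\in P$. Hence
$$P\subset K\subset z+(1+\tau/s)(P-z).$$

**Facets and spectrahedra.** Position $K$ so that $B$ is its maximal inscribed ellipsoid, and take $G=-K^\circ\subset B$. The negatives of the contact points lie in $G$, so (2) holds.

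Identify $(t,x)$ with the affine function $y\mapsto t+\langle x,y\rangle$. Then $\mathcal C$ is the cone of affine functions that are nonnegative on $K$, and $\mathbf 1$ is the constant function. Take $a=(n+1)\mathbf 1$ and choose $\ell$ by Lemma 9.

By Lemma 10(a), the functional $f\mapsto f(0)+\ell(f)$ is nonnegative on $\mathcal C$, and its value $\gamma$ at $\mathbf 1$ lies in $[1,2]$. It therefore has the form
$$f(0)+\ell(f)=\gamma f(z)$$
for some point $z$, and $z\in K$ by separation.

With $\mathcal Q$ from Lemma 11, define
$$P=\{y:\ g(y)\ge0\text{ for all }g\in\mathcal Q\}\supset K.$$
Let $f\in\mathcal C$ be nonzero. Then $f(0)>0$, so $f(z)>0$. The function $f'=sf/(2f(z))$ satisfies $f'(0)+\ell(f')\le s$, and hence lies in $\mathcal F$. By (4), every $y\in P$ satisfies $2n+1+f'(y)\ge0$. Equivalently,
$$f(y)+(\lambda-1)f(z)\ge0,\qquad\lambda=1+\frac{4n+2}s.$$
This holds for all $f\in\mathcal C$, so $z+(y-z)/\lambda\in K$. Thus $K\subset P\subset z+\lambda(K-z)$, and $\lambda\le1+5n/s$.

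In the polyhedral case, $P$ has at most $M+1+T$ facets. In the semidefinite case, $P$ is defined by
$$f_0(y)\ge0,\qquad X_i(y)\ge0\ \ (i\le T),\qquad\sum_{i<j}f_{ij}(y)(h_i+h_j)^2\ge0\ \ (h\in\mathbb R^b).$$
This is a spectrahedron of the form (1), of size $b+1+T$.

Finally, $T\le C_\delta e^{22s}\log^3n$ in the polyhedral case, and $T\le Ce^{22s}\sqrt n\log^2n$ in the semidefinite case. ∎

### 3.5 Proof of the upper bounds in Theorem 1

(a) Apply Theorem 7 with $\delta/2$ in place of $\delta$, and with $s=(\log N)/44$. Since $N\ge(1+\delta)n$, we have $N-(1+\delta/2)n\ge\delta N/4$. For $n\ge n_0(\delta)$, we have $s\ge1$ and $C_{\delta/2}\sqrt N\log^3n\le\delta N/4$. So the polytopes have at most $N$ vertices and at most $N$ facets, respectively. The bounds for $\mathsf S_N$ and $\mathsf L_N$ follow by inclusion.

(b) Take $s=\delta(\log N)/44$, which is at least $1$ for large $n$. Since $\delta\le1/2$, we have $\sqrt n\le N^{1/(1+2\delta)}\le N^{1-\delta}$. The spectrahedron thus has size at most $CN^{1-\delta/2}\log^2n$, which is at most $N$ for $n\ge n_0(\delta)$. ∎

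## 4. Proof of Theorem 2

Choose the constant in the hypothesis $4\le\lambda\le cn/\log n$ small. Then $n$ is large, and $n/\lambda$ is a large multiple of $\log n$.

*Lower bound.* Put $k=\lfloor n/(7\lambda)\rfloor-1$. Then $m>7\lambda-1\ge6\lambda$. Apply Lemma 5 to the class of all invertible affine images of the members of an optimal covering family. With Lemma 6(b), this gives
$$\log\mathcal N(n,\lambda)\ge e^{k/8}\log2-Cn^3-\log n\ge e^{k/9}.$$

*Upper bound.* Put $N=\lceil e^{1000n/\lambda}\rceil\ge2n$. By Theorem 1(a), every body is at distance less than $\lambda/2$ from some $P\in\mathsf V_N$. By John's theorem, we may assume $B\subset P\subset nB$.

Fix a $1/3$-net of $nB$ with at most $(1+6n)^n$ points. Move each vertex of $P$ to a nearest net point, and let $\widetilde P$ be the resulting convex hull. Comparing support functions gives $\frac23P\subset\widetilde P\subset\frac43P$, so $d(P,\widetilde P)\le2$. Hence $\mathcal N(n,\lambda)\le(1+6n)^{nN}$, and $\log\log\mathcal N(n,\lambda)\le Cn/\lambda$. ∎
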